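\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BU}{\mathbb{U}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\BX}{\mathbb{X}}
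\newcommand{\BY}{\mathbb{Y}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bo}{\boldsymbol{0}}
\newcommand{\T}{\textnormal{T}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Approximating Volumes via Sphere Covering:\\ Attaining the B\'ar\'any--F\"uredi Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The volume of an $n$-dimensional convex body given by a membership oracle is hard to approximate without randomness. B\'ar\'any and F\"uredi showed in 1987 and 1988 that a deterministic polynomial-time algorithm must leave a ratio of $(cn/\ln n)^n$ between its upper and lower estimates, and that a ratio of $(1+\epsilon)^n$ requires about $\epsilon^{-(n-1)/2}$ queries. The best known algorithms miss the first bound by a factor $\Theta(\ln n)^n$ and the second by a factor of two in the exponent. We close both gaps. One algorithm attains the ratio $O(n/k)^n$ in time $2^{O(k)}$ times a polynomial, for every $k\le n$. The other attains the ratio $(1+\epsilon)^n$ in time $O(1/\epsilon)^{(n-1)/2}$, up to logarithmic factors that matter only for doubly exponentially small $\epsilon$. Consequently, for every time budget $T$ from polynomial to doubly exponential, the least relative error in the $n$th root of the volume is of order $1/(T^{2/(n-1)}-1)$. The approach comes from sphere coverings for tensor norms: the coordinates are cut into blocks, and each block is covered by a finite set. Its main tools are a method for convex minimization with inexact values and a table of optimal size for approximate membership.
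\end{abstract}

\section{Introduction}\label{sec:introduction}

Many problems in counting, statistics and optimization come down to measuring a convex set of high dimension. In the standard model~\cite{GLS88}, a convex body $\BK\subseteq\R^n$ is given by a membership oracle, a ball inside it and a ball around it. Dyer, Frieze and Kannan~\cite{DFK91} showed that its volume can be estimated to any fixed relative error in randomized polynomial time. No deterministic algorithm can do this~\cite{E86}, which makes the volume a basic example of the power of randomness. This paper determines how well deterministic algorithms can do.

A deterministic algorithm returns two numbers with $L\le\vol\BK\le U$, and its quality is the ratio $U/L$. B\'ar\'any and F\"uredi proved two limits on this ratio. In polynomial time~\cite{BF87}, the worst case satisfies\footnote{This bound is often quoted with the exponent $n/2$, which corresponds to the error of the single estimate $\sqrt{LU}$.}
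\begin{equation}\label{eq:bf1}
\frac{U}{L}\ge\left(\frac{cn}{\ln n}\right)^n,
\end{equation}
where $c>0$ depends on the degree of the polynomial. To guarantee $U/L\le(1+\epsilon)^n$, the number of queries~\cite{BF88} has to be at least
\begin{equation}\label{eq:bf2}
\left(\frac{c}{\epsilon}\right)^{(n-1)/2}
\end{equation}
with a universal $c>0$.

To our knowledge, no algorithm has matched either bound. In polynomial time, ellipsoidal rounding~\cite{GLS88} gives the ratio $O(n^{3/2})^n$, and Betke and Henk~\cite{BH93} lowered it to $n!(1+\epsilon)^n$ in 1993. Better ratios are available for special bodies; see e.g.~\cite{BR21}. In exponential time, Dadush and Vempala~\cite{DV13} obtained the ratio $2^{O(n)}$ in time $2^{O(n)}$. Dadush~\cite{D15} then reached $(1+\epsilon)^n$ in time $O(1/\epsilon)^n$, and pointed out that the exponent is twice that of the lower bound.

Both lower bounds come from the Euclidean ball, and for the ball they are statements about sphere covering. A set $\BH$ of unit vectors is a $\tau$-hitting set if every unit vector has inner product at least $\tau$ with one of them. The ball then lies between $\conv\BH$ and its polar, whose volumes differ by a factor of at most $\tau^{-2n}$. In their work on tensor norms, He, Hu, Jiang and Li~\cite{HHJL23} build a hitting set of polynomial size in two steps:
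\begin{enumerate}
\item Cut the coordinates into blocks of length about $\ln n$;
\item In each block take an $\Omega(1)$-hitting set, which is exponentially large only in the length of the block, and form the union of these sets.
\end{enumerate}
The result has $\tau=\Omega(\sqrt{\ln n/n})$; related polytopes appear earlier in~\cite{BF88,K94}. They then approximate a tensor norm by letting some variables range over the covering and solving a problem of lower order in the remaining ones. For this $\tau$, the quantity $\tau^{-2n}$ has exactly the form~\eqref{eq:bf1}. Likewise, the smallest $(1-\epsilon)$-hitting sets have a size of the form~\eqref{eq:bf2}. The question is therefore whether an arbitrary unknown body can be handled as cheaply as the ball.

We show that it can. For~\eqref{eq:bf1}, we attach to each block a projection of a section of $\BK-\BK$ and cover it in time exponential in the length of the block. An inequality of Rogers and Shephard~\cite{RS58} puts the blocks together. This argument is short, and with blocks of length one it is close to that of~\cite{BH93}.

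Matching~\eqref{eq:bf2} takes most of the paper. We use two blocks of about $n/2$ coordinates. The volume of $\BK$ is the integral, over the first block, of the volumes of the sections along the second. A Riemann sum needs about $\epsilon^{-n/2}$ terms, which is the whole budget, so we cannot compute a section for each term. Instead we compute about $\epsilon^{-n/4}$ sections recursively, at a cost of about $\epsilon^{-n/4}$ each. They fill a table indexed by a covering of a sphere, and every term of the sum is recovered from this table.

The exponent $(n-1)/2$ is familiar from the approximation of convex bodies by polytopes, where it is due to Dudley~\cite{D74} and to Bronshteyn and Ivanov~\cite{BI75}. In fixed dimension, Arya, da Fonseca and Mount~\cite{AFM17} gave a data structure of this size for approximate membership, and Cornelissen, Apers and Gribling~\cite{CAG25} showed that this exponent governs the deterministic query complexity of the volume. Those bounds hide factors depending on $n$, whereas~\eqref{eq:bf2} allows only $2^{O(n)}$. Polytopes and coverings of size $O(1/\epsilon)^{(n-1)/2}$ were obtained by Nasz\'odi, Nazarov and Ryabogin~\cite{NNR20} and in~\cite{AFM23}, by randomized constructions. Even with such a polytope at hand, its volume would still have to be computed in time comparable to its size. Table~\ref{table:list} compares our algorithms with the earlier ones.

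\begin{table}[h]
\centering
\small
\begin{tabular}{|l|l|l|}
\hline
Algorithm & Ratio $U/L$ & Time \\
\hline
Gr\"otschel, Lov\'asz and Schrijver~\cite{GLS88} & $O(n^{3/2})^n$ & polynomial \\
Betke and Henk~\cite{BH93} & $O(n)^n$ & polynomial \\
Dadush and Vempala~\cite{DV13} & $2^{O(n)}$ & $2^{O(n)}$ \\
Dadush~\cite{D15} & $(1+\epsilon)^n$ & $O(1/\epsilon)^n$ \\
\hline
Theorem~\ref{thm:coarse} with $k=\Theta(\ln n)$ & $O(n/\ln n)^n$ & polynomial \\
Theorem~\ref{thm:coarse} & $O(n/k)^n$ & $2^{O(k)}$ \\
Theorem~\ref{thm:fine} & $(1+\epsilon)^n$ & $O(1/\epsilon)^{(n-1)/2}$ \\
\hline
\end{tabular}
\caption{Deterministic approximations of the volume (polynomial factors omitted; $\epsilon\ge4^{-2^{\sqrt n}}$)}\label{table:list}
\end{table}

Section~\ref{sec:cover} develops the coverings. We recall lattice coverings (Section~\ref{sec:lattice}), use them to minimize a convex function whose values are inexact (Section~\ref{sec:level}), and construct the table (Section~\ref{sec:table}). The two volume algorithms are in Sections~\ref{sec:coarse} and~\ref{sec:fine}, and Section~\ref{sec:optimal} compares them with the lower bounds. Section~\ref{sec:remark} lists what remains open.

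\subsection*{Some notations and conventions}

Vectors are written in bold lowercase, sets in blackboard bold, and lattices as $\Lambda$. The Euclidean norm is $\|\cdot\|$ and its unit ball is $\BB$, in the dimension given by the context. A symmetric body is symmetric about the origin. If $\bo$ is interior to a convex body $\BK$, then
\[
\|\bx\|_\BK:=\min\{t\ge0:\bx\in t\BK\}\quad\mbox{and}\quad
\BK^\circ:=\{\by:\bx^\T\by\le1\mbox{ for all }\bx\in\BK\}
\]
are its gauge and its polar. For $\bc\in\BK$ we put $\BK[\bc]:=(\BK-\bc)\cap(\bc-\BK)$. The least number of translates of $\BD$ that cover $\BA$ is $N(\BA,\BD)$. Constants in $O(\cdot)$ and $\Theta(\cdot)$ are universal.

The input is a convex body $\BK\subseteq\R^n$ with $n\ge2$. It is given by an exact membership oracle and by $\ba,r,R$ with $\ba+r\BB\subseteq\BK\subseteq\ba+R\BB$. As in~\cite{DV13}, time means oracle calls plus arithmetic operations. The notation $O^*(\cdot)$ hides a polynomial in the dimension, in $\ln(R/r)$, and in the logarithms of the reciprocal accuracies involved.

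An auxiliary body is \emph{presented} if it comes with such a center and radii and with a weak membership oracle, that is, one that may err within any prescribed distance of the boundary. We use the following consequences of the ellipsoid method~\cite[Chapter~4]{GLS88}, all of which take deterministic polynomial time. Convex functions can be minimized approximately over a presented body. Projections, sections through the center, products, Minkowski sums, and polars or intersections of bodies centered at the origin are again presented. An affine map can be found after which $R/r\le2n^2$. We never nest these operations more than a fixed number of times.

\section{Covering by lattices and grids}\label{sec:cover}

The goal of this section is to turn a slow approximate membership procedure into a fast one, while calling the slow one as rarely as possible. Approximation is measured by dilation, since dilating a body in $\R^n$ by $1+\epsilon$ multiplies its volume by $(1+\epsilon)^n$.

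\begin{definition}
Let $\BQ$ be a convex body with $\bo$ in its interior and let $0<\nu<1$. A $\nu$-test for $\BQ$ is a deterministic procedure that accepts or rejects any given point, accepts all points of $(1-\nu)\BQ$, and rejects all points outside $(1+\nu)\BQ$.
\end{definition}

In dimension $d$ we can afford factors $2^{O(d)}$ in the time, but only constant factors in $\nu$. This rule shapes all the constructions below.

\subsection{Lattice coverings of density $2^{O(d)}$}\label{sec:lattice}

Two known algorithms take the place of the $\Omega(1)$-hitting sets when the ball is replaced by a general body.

\begin{theorem}[Dadush and Vempala~\cite{DV13}; Dadush~\cite{D15}]\label{thm:known}
There is a universal constant $\kappa\ge1$ such that, for any presented convex body $\BK\subseteq\R^d$, the following can be computed deterministically in time $O^*(2^{O(d)})$.
\begin{enumerate}
\item[(i)] An ellipsoid $\BE$ with $N(\BK,\BE)N(\BE,\BK)\le\kappa^d$.
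\item[(ii)] A point $\bc\in\BK$ and a basis of a lattice $\Lambda$ with $\Lambda+\BK[\bc]=\R^d$ and $\vol\BK\le\kappa^d\det\Lambda$.
\end{enumerate}
Moreover, for any presented convex body $\BA$, a subset of $\Lambda$ containing $\Lambda\cap\BA$ can be listed in time $O^*(2^{O(d)}N(\BA,\BK))$.
\end{theorem}

Part (i) is~\cite[Theorem~1.1]{DV13}. The rest is the enumerable thin lattice covering of~\cite{D15}. Since $\Lambda+\BK[\bc]=\R^d$, part (ii) gives
\begin{equation}\label{eq:det}
\det\Lambda\le\vol\BK[\bc]\le\vol\BK\le\kappa^d\det\Lambda.
\end{equation}
We also use the Brunn--Minkowski and Rogers--Shephard~\cite{RS57} bounds
\begin{equation}\label{eq:difference}
2^d\vol\BK\le\vol(\BK-\BK)\le4^d\vol\BK,
\end{equation}
and three standard estimates of covering numbers.

\begin{lemma}\label{thm:numbers}
Let $\BA,\BD\subseteq\R^d$ be convex bodies with $\bo\in\BA$ and $\BD$ symmetric.
\begin{enumerate}
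\item[(i)] If $\BD\subseteq\BA$ and $t\ge1$, then $N(t\BA,\BD)\le N(t(\BA-\BA),\BD)\le(12t)^d\vol\BA/\vol\BD$.
\item[(ii)] $\BA\subseteq2N(\BA,\BD)\,\BD$.
\item[(iii)] $N(\BD^\circ,\BB)\le2^{O(d)}N(\BB,\BD)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take a maximal set of points in $t(\BA-\BA)$ whose translates of $\BD/2$ are disjoint. Their translates of $\BD$ cover $t(\BA-\BA)$. The disjoint translates lie in $\frac{3t}{2}(\BA-\BA)$, so~\eqref{eq:difference} bounds their number. For (ii), a segment from $\bo$ to $\bx\in\BA$ has length $\|\bx\|_\BD$ in the norm of $\BD$, and each translate of $\BD$ covers a length of at most two. Part (iii) is the duality theorem of K\"onig and Milman~\cite{KM87}.
\end{proof}

\subsection{Hitting sets for level sets}\label{sec:level}

We shall minimize convex functions whose values are known only approximately. Polynomial-time methods for this task, such as the randomized one in~\cite{BLNR15}, multiply the error by a factor that grows with the dimension. With $2^{O(d)}$ evaluations a factor of three is enough.

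Let $G:\R^d\to\R$ be convex, and let $\BX$ be a cube in which $G$ attains its minimum $G^*$. We are given numbers $\Delta_0\ge\eta_0>0$ with $G\le G^*+\Delta_0$ on $\BX$. We can evaluate a function $\widetilde G$ that satisfies
\begin{equation}\label{eq:noise}
|\widetilde G(\bx)-G(\bx)|\le\eta+\gamma\,(G(\bx)-G^*)\quad\mbox{for all }\bx\in\BX,\qquad\mbox{where }\gamma:=\frac1{100}.
\end{equation}
The number $\eta\ge\eta_0$ need not be known. The algorithm follows the level sets of $G$ downward, keeping a polytope inside each of them.

\begin{algorithm}\label{alg:level}
Given $\BX$, $\Delta_0$, $\eta_0$ and $\widetilde G$, estimate $G^*$.

\noindent\hrulefill
\begin{enumerate}
\item Set $\BP=\BX$ and $\Delta=\Delta_0$.
\item Compute $\bc$ and $\Lambda$ for $\BP$ by Theorem~\ref{thm:known}, and list a set $\Lambda'\subseteq\Lambda$ containing $\Lambda\cap801(\BP-\BP)$. Evaluate $\widetilde G$ on $\BH=\BX\cap(\bc+\gamma\Lambda')$ and let $\mu$ be the least of these values.
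\item If $\Delta\ge\eta_0$, replace $\BP$ by $\BP'=\conv\{\bv\in\BH:\widetilde G(\bv)\le\mu+\Delta/4\}$, halve $\Delta$, and go to Step~2.
\item Output the least value of $\widetilde G$ seen in any round.
\end{enumerate}
\noindent\hrulefill
\end{algorithm}

Each round runs under a time limit $O^*(2^{O(d)})$ that is specified in the proof below. If a round exceeds it or cannot be carried out, the algorithm goes to Step~4.

\begin{proposition}\label{thm:level}
The output of Algorithm~\ref{alg:level} differs from $G^*$ by at most $3\eta$. The algorithm uses $O^*(2^{O(d)})$ operations and evaluations, the hidden factor being polynomial in $d$ and $\ln(\Delta_0/\eta_0)$.
\end{proposition}
\begin{proof}
Subtracting a constant from $G$ and $\widetilde G$, we may assume $G^*=0$. Then
\[
(1-\gamma)G-\eta\le\widetilde G\le(1+\gamma)G+\eta\quad\mbox{on }\BX.
\]
In particular no value below $-\eta$ is ever seen. Put $\BL(t)=\{\bx\in\BX:G(\bx)\le t\}$ and $\BW(t)=\BL(t)-\BL(t)$. Contracting toward a minimizer shows that
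\begin{equation}\label{eq:contract}
\BW(at)\subseteq a\BW(t)\quad\mbox{for }a\ge1.
\end{equation}
We claim that
\begin{equation}\label{eq:invariant}
\BP\subseteq\BL(\Delta)\quad\mbox{and}\quad\BW(\Delta)\subseteq8(\BP-\BP)
\end{equation}
in all rounds up to and including the first one with $\gamma\Delta<\eta$. This holds at the start, as $\BL(\Delta_0)=\BX$.

Consider a round satisfying~\eqref{eq:invariant}, and let $\bx\in\BL(\Delta)$. Since $\bc\in\BP$, we have $\bx-\bc\in8(\BP-\BP)$. The set $\frac{1-\gamma}{\gamma}(\bx-\bc)+\BP[\bc]$ contains a point of $\Lambda$, and it lies in $801(\BP-\BP)$. Hence $\BH$ contains a point $\bv(\bx)$ with
\begin{equation}\label{eq:hit}
\bv(\bx)\in(1-\gamma)\bx+\gamma\BP,\quad\mbox{and so}\quad G(\bv(\bx))\le G(\bx)+\gamma\Delta.
\end{equation}
Taking $\bx$ to be a minimizer gives
\begin{equation}\label{eq:mu}
-\eta\le\mu\le(1+\gamma)\gamma\Delta+\eta.
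\end{equation}

Suppose that $\eta\le\gamma\Delta$ in this round. Then $-\gamma\Delta\le\mu\le3\gamma\Delta$. Every point kept in Step~3 has $G\le(\frac14+4\gamma)\Delta/(1-\gamma)\le\Delta/2$, so $\BP'\subseteq\BL(\Delta/2)$. For $\bx\in\BL(\Delta/8)$ the point $\bv(\bx)$ is kept, because
\[
\widetilde G(\bv(\bx))\le(1+\gamma)\left(\tfrac18+\gamma\right)\Delta+\gamma\Delta\le\left(\tfrac14-\gamma\right)\Delta.
\]
By~\eqref{eq:hit},~\eqref{eq:invariant} and~\eqref{eq:contract},
\[
(1-\gamma)\BW(\Delta/8)\subseteq(\BP'-\BP')+\gamma(\BP-\BP)\subseteq(\BP'-\BP')+8\gamma\BW(\Delta/8).
\]
Comparing support functions yields $(1-9\gamma)\BW(\Delta/8)\subseteq\BP'-\BP'$. Therefore $\BW(\Delta/2)\subseteq4\BW(\Delta/8)\subseteq8(\BP'-\BP')$, which proves the claim.

In a round satisfying~\eqref{eq:invariant}, we have $\BP-\BP\supseteq\frac{\Delta}{8\Delta_0}(\BX-\BX)$ and $\Delta\ge\eta_0/2$. By John's theorem, $\BP$ contains a ball whose radius is at least $\eta_0/(32d\Delta_0)$ times the side of $\BX$. Linear optimization over $\BP$ is a scan of the points that generate it, so the ellipsoid method provides a presentation of $\BP$. By Lemma~\ref{thm:numbers}(i) and~\eqref{eq:det}, $N(801(\BP-\BP),\BP)=2^{O(d)}$. Thus $\Lambda'$ has $O^*(2^{O(d)})$ points, however many points generated $\BP$, and the round takes time $O^*(2^{O(d)})$. We take this bound as the time limit.

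It follows that the first round with $\gamma\Delta<\eta$ is reached and completed. There~\eqref{eq:mu} gives $\mu\le3\eta$, so the output lies in $[-\eta,3\eta]$. The number of rounds is at most $2+\log_2(\Delta_0/\eta_0)$.
\end{proof}

\subsection{An $O(1/\nu)^{(d-1)/2}$-point table for membership}\label{sec:table}

A smooth function can be interpolated with error $O(\nu)$ from a grid of mesh $\sqrt\nu$. A gauge is not smooth, so we tabulate its Moreau envelope~\cite{M65} and recover the gauge by duality. This is a relative of the nearest-point constructions in~\cite{D74,BI75}. For a convex body $\BQ\subseteq\R^d$ with $\bo$ in its interior, let
\[
f(\bx):=\tfrac12\|\bx\|_\BQ^2\quad\mbox{and}\quad
\varphi(\bz):=\min_{\bx}\left\{f(\bx)+\tfrac12\|\bx-\bz\|^2\right\}.
\]
Let $\bp(\bz)$ be the unique minimizer, and define
\[
s(\bz):=\|\bp(\bz)\|_\BQ\quad\mbox{and}\quad
\Gamma(\bx,\bz):=f(\bx)+\tfrac12\|\bx-\bz\|^2-\varphi(\bz).
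\]
The next lemma rests on Minty's parametrization~\cite{M62} of a primal point and a dual point by their sum.

\begin{lemma}\label{thm:envelope}
The following hold for all $\bx,\bz,\bz'\in\R^d$.
\begin{enumerate}
\item[(i)] Both $\varphi$ and $\frac12\|\cdot\|^2-\varphi$ are convex. For $t\ge0$, $\varphi(t\bz)=t^2\varphi(\bz)$ and $s(t\bz)=ts(\bz)$.
\item[(ii)] $\bz\in s(\bz)(\BQ+\BQ^\circ)$ and $|s(\bz)-s(\bz')|\le\frac12\|\bz-\bz'\|$. In particular, $2\BB\subseteq\BQ+\BQ^\circ$.
\item[(iii)] $\Gamma(\bx,\bz)\ge\frac12(\|\bx\|_\BQ-s(\bz))^2$. Hence $\|\bx\|_\BQ^2\le2s(\bz)^2+4\Gamma(\bx,\bz)$ and $s(\bz)^2\le2\|\bx\|_\BQ^2+4\Gamma(\bx,\bz)$.
\item[(iv)] $\Gamma(\cdot,\bz)$ vanishes at a point of $\|\bz\|\,\BB$, and $\Gamma(\bx,\cdot)$ vanishes at a point of $\|\bx\|_\BQ(\BQ+\BQ^\circ)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\varphi$ is a partial minimum of a jointly convex function, and $\frac12\|\bz\|^2-\varphi(\bz)$ is a maximum of affine functions of $\bz$. The homogeneity is inherited from $f$. This proves (i).

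The conjugate of $f$ is $\frac12\|\cdot\|_{\BQ^\circ}^2$, and $\bx^\T\by\le\|\bx\|_\BQ\|\by\|_{\BQ^\circ}$ for all $\bx,\by$. So $\by\in\partial f(\bx)$ if and only if $\|\by\|_{\BQ^\circ}=\|\bx\|_\BQ$ and $\bx^\T\by=\|\bx\|_\BQ^2$. Also, $\bx=\bp(\bz)$ if and only if $\bz-\bx\in\partial f(\bx)$. Writing $\bp=\bp(\bz)$, $\by=\bz-\bp$ and $s=s(\bz)$, we obtain
\[
\|\bp\|_\BQ=\|\by\|_{\BQ^\circ}=s\quad\mbox{and}\quad\bp^\T\by=s^2.
\]
Thus $\bz\in s(\BQ+\BQ^\circ)$. With primes marking the same objects for $\bz'$,
\[
(s-s')^2\le(\bp-\bp')^\T(\by-\by')\le\tfrac14\|(\bp-\bp')+(\by-\by')\|^2=\tfrac14\|\bz-\bz'\|^2.
\]
Taking $\bz'=\bo$ gives $s\le\|\bz\|/2$, and (ii) follows. For (iii), expand $\|\bx-\bp-\by\|^2$ to get
\[
\Gamma(\bx,\bz)=f(\bx)-\tfrac12s^2-\by^\T(\bx-\bp)+\tfrac12\|\bx-\bp\|^2\ge f(\bx)+\tfrac12s^2-s\|\bx\|_\BQ.
\]
For (iv), $\Gamma(\bp,\bz)=0$ and $\|\bz\|^2=\|\bp\|^2+\|\by\|^2+2s^2\ge\|\bp\|^2$. Finally, if $\bw\in\partial f(\bx)$, then $\bp(\bx+\bw)=\bx$, so $\Gamma(\bx,\bx+\bw)=0$ and $s(\bx+\bw)=\|\bx\|_\BQ$.
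\end{proof}

Now suppose that we have a $\nu$-test for $\BQ$ with $\nu\le10^{-4}$, and presented symmetric bodies $\BD$ and $\BA$ with
\begin{equation}\label{eq:sandwich}
\BD\subseteq\BQ\subseteq\BA\quad\mbox{and}\quad\vol\BA\le2^{O(d)}\vol\BD.
\end{equation}
We first choose the Euclidean structure. Apply a linear map that takes the ellipsoid of Theorem~\ref{thm:known}(i) for $\BD$ to $\BB$, up to a factor of two. By Lemma~\ref{thm:numbers}, each of $N(\BB,\BD)$, $N(\BA,\BB)$ and $N(\BD^\circ,\BB)$ is then $2^{O(d)}$. Consider the presented symmetric body
\[
\BM:=\BA+\BD^\circ\supseteq\BQ+\BQ^\circ.
\]
It is covered by $2^{O(d)}$ translates of $2\BB$. By Lemmas~\ref{thm:numbers}(ii) and~\ref{thm:envelope}(ii), there is a known $\rho=2^{O(d)}$ such that
\begin{equation}\label{eq:position}
\rho^{-1}\BB\subseteq\BQ\subseteq\BM,\qquad2\BB\subseteq\BM\subseteq\rho\BB,\qquad\vol\BM\le2^{O(d)}\vol\BB,\qquad\|\bz\|_\BM\le s(\bz).
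\end{equation}

The table is indexed by a covering of the unit sphere of $\BM$. Choose a rational $\delta\in[\sqrt\nu/2,\sqrt\nu]$, let $h=\delta/\lceil\sqrt d\rceil$, and put
\[
\BH(\nu):=\left\{\bv\in h\BZ^d:1-2\delta\le\|\bv\|_\BM\le1+2\delta\right\}.
\]
The cells $\bv+[0,h)^d$ with $\bv\in\BH(\nu)$ are disjoint and have diameter at most $\delta$. They lie in the shell $1-3\delta\le\|\cdot\|_\BM\le1+3\delta$. As $\vol\BB=O(1/\sqrt d)^d$, we get
\begin{equation}\label{eq:size}
|\BH(\nu)|\le\left((1+3\delta)^d-(1-3\delta)^d\right)\frac{\vol\BM}{h^d}\le2^{O(d)}\nu^{-(d-1)/2}.
\end{equation}

The given test provides approximate values of $f$. For $\bx\ne\bo$, bisection finds $t'<t\le(1+\nu)t'$ such that $\bx/t$ is accepted and $\bx/t'$ is rejected. By~\eqref{eq:position} this takes $O(d+\ln(1/\nu))$ tests. Then $\frac{1}{1+\nu}\le t/\|\bx\|_\BQ\le\frac{1+\nu}{1-\nu}$. With $\widetilde f(\bx):=t^2/2$ and $\widetilde f(\bo):=0$, we have
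\begin{equation}\label{eq:ftilde}
|\widetilde f(\bx)-f(\bx)|\le5\nu f(\bx).
\end{equation}

\begin{algorithm}\label{alg:table}
Given a $\nu$-test for $\BQ$ and a point $\bx$, accept or reject $\bx$. Step~3 is the main routine. It calls Step~2, which calls Step~1.

\noindent\hrulefill
\begin{enumerate}
\item The first time that the entry $\widehat\varphi(\bv)$ of some $\bv\in\BH(\nu)$ is needed, run Algorithm~\ref{alg:level} with $\widetilde G=\widetilde f+\frac12\|\cdot-\bv\|^2$, $\BX=[-2\rho,2\rho]^d$ and $\eta_0=\nu$. Store the output as $\widehat\varphi(\bv)$ for all later executions.
\item To evaluate $\widetilde\varphi$ at $\bz\ne\bo$, find $\sigma>0$ with $1-\delta\le\|\bz/\sigma\|_\BM\le1+\delta$. Write $\bz/\sigma$ as a convex combination $\sum_{\bv}\alpha_{\bv}\bv$ of the vertices of its grid cell, and set $\widetilde\varphi(\bz)=\sigma^2\sum_{\bv}\alpha_{\bv}\widehat\varphi(\bv)$. Set $\widetilde\varphi(\bo)=0$.
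\item Reject if $\|\bx\|>\rho$. Otherwise run Algorithm~\ref{alg:level} with $\widetilde G=\frac12\|\bx-\cdot\|^2-\widetilde\varphi$, $\BX=[-\rho^3,\rho^3]^d$ and $\eta_0=\nu$. Accept if and only if the output is at least $-\frac12$.
\end{enumerate}
\noindent\hrulefill
\end{algorithm}

In both calls of Algorithm~\ref{alg:level} we can take $\Delta_0=2^{O(d)}$, by~\eqref{eq:position} and $0\le\varphi\le\frac12\|\cdot\|^2$.

\begin{theorem}\label{thm:table}
Assume~\eqref{eq:sandwich} and $\nu\le10^{-4}$. Then Algorithm~\ref{alg:table} is a $300\nu$-test for $\BQ$. Any $J$ executions together call the given $\nu$-test $O^*(2^{O(d)}\nu^{-(d-1)/2})$ times. Apart from these calls, they take time $O^*(2^{O(d)}(J+\nu^{-(d-1)/2}))$.
\end{theorem}
\begin{proof}
We follow the error through the three steps. In Step~1 the exact objective is $G=\varphi(\bv)+\Gamma(\cdot,\bv)$. Its minimum $\varphi(\bv)$ is attained in the cube, by Lemma~\ref{thm:envelope}(iv). By~\eqref{eq:ftilde} and Lemma~\ref{thm:envelope}(iii),
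\[
|\widetilde G-G|\le5\nu s(\bv)^2+10\nu(G-G^*).
\]
Since $s(\bv)\ge\|\bv\|_\BM\ge\frac12$, condition~\eqref{eq:noise} holds with $\eta=5\nu s(\bv)^2\ge\nu$. Proposition~\ref{thm:level} gives
\[
|\widehat\varphi(\bv)-\varphi(\bv)|\le15\nu s(\bv)^2.
\]

In Step~2 put $\bw=\bz/\sigma$, so that $s(\bw)\ge\|\bw\|_\BM\ge\frac12$. Each vertex $\bv$ of the cell of $\bw$ has $\|\bv-\bw\|\le\delta$. Hence $\bv\in\BH(\nu)$ and $s(\bv)\le s(\bw)+\delta/2\le1.1s(\bw)$. The two convexity statements in Lemma~\ref{thm:envelope}(i) give
\[
0\le\sum_{\bv}\alpha_{\bv}\varphi(\bv)-\varphi(\bw)\le\frac12\sum_{\bv}\alpha_{\bv}\|\bv-\bw\|^2\le\frac\nu2\le2\nu s(\bw)^2.
\]
Adding the errors of the entries and multiplying by $\sigma^2$, we obtain
\[
|\widetilde\varphi(\bz)-\varphi(\bz)|\le21\nu s(\bz)^2\quad\mbox{for all }\bz.
\]

In Step~3, a point with $\|\bx\|>\rho$ lies outside $\BQ$ and may be rejected. Otherwise $\|\bx\|_\BQ\le\rho^2$. The exact objective is now $G=-f(\bx)+\Gamma(\bx,\cdot)$, which is convex by Lemma~\ref{thm:envelope}(i). Its minimum $-f(\bx)$ is attained in the cube, by Lemma~\ref{thm:envelope}(iv). By Lemma~\ref{thm:envelope}(iii),
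\[
|\widetilde G-G|\le84\nu f(\bx)+84\nu(G-G^*),
\]
so~\eqref{eq:noise} holds with $\eta=84\nu f(\bx)+\nu$. The output $\mu$ therefore satisfies $|\mu+f(\bx)|\le252\nu f(\bx)+3\nu$. If $\|\bx\|_\BQ\le1-300\nu$, then $f(\bx)\le\frac12-150\nu$ and
\[
-\mu\le\tfrac12-150\nu+126\nu+3\nu<\tfrac12,
\]
so $\bx$ is accepted. If $\|\bx\|_\BQ>1+300\nu$, then $f(\bx)>\frac12+300\nu$ and
\[
-\mu\ge(1-252\nu)\left(\tfrac12+300\nu\right)-3\nu>\tfrac12,
\]
so $\bx$ is rejected.

The given test is called only in Step~1. That step runs at most once for each point of $\BH(\nu)$, using $O^*(2^{O(d)})$ calls and operations. We keep the entries in a balanced search tree. The rest of one execution then consists of $O^*(2^{O(d)})$ operations and evaluations of $\widetilde\varphi$, each of which reads at most $2^d$ entries. The bounds follow from~\eqref{eq:size}.
\end{proof}

\section{Approximating the volume}\label{sec:volume}

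We now apply the coverings to the volume, measuring the quality of an algorithm as follows.

\begin{definition}
A deterministic algorithm has approximation bound $\beta\ge1$ if, for every input body $\BK\subseteq\R^n$, it returns $L,U>0$ with $L\le\vol\BK\le U$ and $U/L\le\beta$.
\end{definition}

\subsection{Approximation bound $O(n/k)^n$}\label{sec:coarse}

Write $\R^n=\R^{k_1}\times\dots\times\R^{k_q}$. For a symmetric convex body $\BW\subseteq\R^n$, define one body in each block by
\begin{equation}\label{eq:blocks}
\BW_j:=\left\{\bx_j\in\R^{k_j}:(\bx_1,\dots,\bx_j,\bo,\dots,\bo)\in\BW\mbox{ for some }\bx_1,\dots,\bx_{j-1}\right\}.
\end{equation}
In~\cite{HHJL23} a vector of one block is padded with zeros on both sides. Here the earlier blocks are left free. This triangular arrangement suits the volume, which is unchanged by shearing. The following is an iterated form of the section--projection inequality of Rogers and Shephard~\cite{RS58}.

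\begin{lemma}\label{thm:blocks}
It holds that $q^{-n}\prod_{j=1}^q\vol\BW_j\le\vol\BW\le\prod_{j=1}^q\vol\BW_j$.
\end{lemma}
\begin{proof}
Let $\BU_j$ be the section of $\BW$ by the first $j$ blocks, and let $n_j=k_1+\dots+k_j$. Then $\BU_1=\BW_1$ and $\BU_q=\BW$. For $j\ge2$, the body $\BU_j$ projects onto $\BW_j$, and its fiber over $\bo$ is $\BU_{j-1}$.

The fibers over $\bx$ and $-\bx$ have equal volume, and their Minkowski average lies in $\BU_{j-1}$. By the Brunn--Minkowski inequality no fiber has larger volume than $\BU_{j-1}$. Hence $\vol\BU_j\le\vol\BU_{j-1}\vol\BW_j$.

By convexity, the fiber over $\bx$ contains a translate of $(1-\|\bx\|_{\BW_j})\BU_{j-1}$. Hence
\[
\frac{\vol\BU_j}{\vol\BU_{j-1}\vol\BW_j}\ge k_j\int_0^1t^{k_j-1}(1-t)^{n_{j-1}}\,dt=\frac{k_j!\,n_{j-1}!}{n_j!}.
\]
Multiply over $j$ and use $n!/(k_1!\cdots k_q!)\le q^n$.
\end{proof}

\begin{algorithm}\label{alg:coarse}
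Given $\BK\subseteq\R^n$ and an integer $1\le k\le n$, find bounds on $\vol\BK$.

\noindent\hrulefill
\begin{enumerate}
\item Cut the coordinates into $q=\lfloor n/k\rfloor$ blocks with lengths between $k$ and $2k$. Let $\BW=\BK-\BK$.
\item For each body $\BW_j$ in~\eqref{eq:blocks}, compute a lattice $\Lambda_j$ by Theorem~\ref{thm:known}(ii). Let $\omega=\prod_{j=1}^q\det\Lambda_j$.
\item Output $L=(4q)^{-n}\omega$ and $U=(\kappa/2)^n\omega$.
\end{enumerate}
\noindent\hrulefill
\end{algorithm}

\begin{theorem}\label{thm:coarse}
Algorithm~\ref{alg:coarse} is deterministic, runs in time $O^*(2^{O(k)})$, and has approximation bound $(2\kappa n/k)^n$. In particular, for every fixed $c>0$, the approximation bound $(cn/\ln n)^n$ is attained in polynomial time for all large $n$.
\end{theorem}
\begin{proof}
By~\eqref{eq:det} and Lemma~\ref{thm:blocks}, $q^{-n}\omega\le\vol\BW\le\kappa^n\omega$. With~\eqref{eq:difference} this gives $L\le\vol\BK\le U$, and $U/L=(2\kappa q)^n$. Each $\BW_j$ is a projection of a central section of $\BK-\BK$, and lies between $2r\BB$ and $2R\BB$. It is therefore presented at polynomial cost. Its dimension is at most $2k$, so Step~2 takes time $O^*(2^{O(k)})$. For the last statement take $k=\lceil(2\kappa/c)\ln n\rceil$.
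\end{proof}

\subsection{Approximation bound $(1+\epsilon)^n$}\label{sec:fine}

Call $V$ an \emph{$\epsilon$-estimate} of $\BK\subseteq\R^n$ if
\[
(1-\epsilon)^n\vol\BK\le V\le(1+\epsilon)^n\vol\BK.
\]
We compute such an estimate for $0<\epsilon\le\frac1{20}$ by recursion on the dimension. The recursion ends in the plane, where the construction of~\cite{BI75} applies directly.

\begin{lemma}\label{thm:plane}
For $n=2$, an $\epsilon$-estimate can be computed in time $O^*(\epsilon^{-1/2})$.
\end{lemma}
\begin{proof}
After an affine map, $\BB\subseteq\BK\subseteq8\BB$. Choose $O(\epsilon^{-1/2})$ points $\bz_j$ such that every point of the circle of radius $9$ is within $\sqrt\epsilon$ of one of them. Let $\bp_j$ be the point of $\BK$ nearest to $\bz_j$. Compute each $\bp_j$ to within $\epsilon/2$, and let $\BP$ be the convex hull of the computed points.

Given a unit vector $\bu$, let $\bx$ maximize $\bu^\T\bx$ over $\BK$. The point $\bz=\bx+t\bu$ lies on the circle for some $t\ge1$. Choose $j$ with $\|\bz-\bz_j\|^2\le\epsilon$. Since $(\bz_j-\bp_j)^\T(\bx-\bp_j)\le0$,
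\[
t\,\bu^\T(\bx-\bp_j)\le(\bz-\bz_j)^\T(\bx-\bp_j)-\|\bx-\bp_j\|^2\le\epsilon/4.
\]
So the support functions of $\BP$ and $\BK$ differ by at most $\epsilon$ on unit vectors. As $\BB\subseteq\BK$, we get $(1-\epsilon)\BK\subseteq\BP\subseteq(1+\epsilon)\BK$. The area of $\BP$ is found by a planar convex hull algorithm.
\end{proof}

Now let $n\ge3$. Write $\R^n=\R^m\times\R^k$, where
\[
m=\left\lfloor\frac{n-1}{2}\right\rfloor\quad\mbox{and}\quad k=n-m,\qquad\mbox{so that}\quad\frac n2\le k\le\frac{3n}{4}\quad\mbox{and}\quad m+1\ge\frac n2.
\]
Move the point $\bc$ of Theorem~\ref{thm:known}(ii) to the origin. By~\eqref{eq:det} and Lemma~\ref{thm:numbers},
\begin{equation}\label{eq:center}
N(\BK,\BK[\bo])\le N(\BK-\BK,\BK[\bo])\le(12\kappa)^n\quad\mbox{and}\quad r'\BB\subseteq\BK[\bo],\quad\mbox{where }r':=(12\kappa)^{-n}r.
\end{equation}
Let $\BP$ and $\BY$ be the projections of $\BK$ and $\BK[\bo]$ to $\R^m$. For $\bx\in\BP$, put $\BK_{\bx}=\{\bu\in\R^k:(\bx,\bu)\in\BK\}$ and $g(\bx)=(\vol\BK_{\bx})^{1/k}$. The function $g$ is upper semicontinuous, and it is concave by the Brunn--Minkowski inequality. Therefore
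\[
\BQ:=\left\{(\bx,t)\in\R^{m+1}:\bx\in\BP,\ |t|\le g(\bx)\right\}
\]
is a convex body. It has about half the dimension of $\BK$, and it determines $\vol\BK=\int_\BP g^k$. The next lemma supplies what Theorem~\ref{thm:table} needs for $\BQ$. Let $b:=(12\kappa)^2$.

\begin{lemma}\label{thm:profile}
The body $\BQ$ has the following properties.
\begin{enumerate}
\item[(i)] $g\le b\,g(\bo)$ on $\BP$.
\item[(ii)] If $g(\bo)/2\le\tau\le g(\bo)$, then $\BD=\frac12(\BY\times[-\tau,\tau])$ and $\BA=(\BP-\BP)\times[-2b\tau,2b\tau]$ satisfy~\eqref{eq:sandwich} with $d=m+1$.
\item[(iii)] A $\nu$-test for $\BQ$ can be carried out in time $O^*(1)$, plus the time for at most one $(\nu/b)$-estimate of a section $\BK_{\bx}$. This section is given with a center and with radii $\nu r'/2$ and $2R$.
\end{enumerate}
\end{lemma}
\begin{proof}
As in Lemma~\ref{thm:blocks}, no section of the symmetric body $\BK[\bo]$ parallel to $\R^k$ has larger volume than the central one. So~\eqref{eq:center} gives $g(\bx)^k\le(12\kappa)^ng(\bo)^k$, and (i) follows from $k\ge n/2$.

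For (ii), $\BQ$ contains $\BY\times\{0\}$ and $\{\bo\}\times[-\tau,\tau]$, hence their average $\BD$. Part (i) gives $\BQ\subseteq\BA$. By~\eqref{eq:difference} and~\eqref{eq:center}, $\vol(\BP-\BP)\le4^m(12\kappa)^n\vol\BY$. Since $n\le2d$, the volume condition holds.

For (iii), let $(\bx,t)$ be given. The minimum of $\|(\bx,\bu)\|_\BK$ over $\bu$ is $\|\bx\|_\BP$. By the ellipsoid method we either conclude that $\|\bx\|_\BP>1-\nu$ and reject, or find $\bu$ with $\|(\bx,\bu)\|_\BK\le1-\nu/2$. In the second case $\BK_{\bx}$ lies between the balls of radii $\nu r'/2$ and $2R$ about $\bu$, and it inherits an exact membership oracle from $\BK$. Compute a $(\nu/b)$-estimate $V_{\bx}$ of it, and accept if and only if $|t|^k\le V_{\bx}$. By (i),
\[
|V_{\bx}^{1/k}-g(\bx)|\le\nu g(\bo).
\]
If $(\bx,t)\in(1-\nu)\BQ$, then we are in the second case, and concavity gives $g(\bx)\ge|t|+\nu g(\bo)$. So the point is accepted. Conversely, an accepted point has $\bx\in\BP$ and $|t|\le g(\bx)+\nu g(\bo)$, so it lies in $\BQ+\nu\BQ=(1+\nu)\BQ$.
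\end{proof}

\begin{algorithm}\label{alg:fine}
Given $\BK\subseteq\R^n$ and $0<\epsilon\le\frac1{20}$, find an $\epsilon$-estimate of $\BK$.

\noindent\hrulefill
\begin{enumerate}
\item If $n=2$, use Lemma~\ref{thm:plane} and stop. Otherwise center $\BK$ as above, and let $\theta=\epsilon/3$ and $\nu=\theta/300$. From a recursive $(\nu/b)$-estimate of $\BK_{\bo}$, find $\tau\in[g(\bo)/2,g(\bo)]$.
\item Take the $\nu$-test of Lemma~\ref{thm:profile}(iii), with its estimates computed recursively. Turn it into a $\theta$-test for $\BQ$ by Algorithm~\ref{alg:table}.
\item Compute a lattice $\Lambda$ for $\BY$ by Theorem~\ref{thm:known}(ii), and list a subset of $\theta\Lambda$ containing $\theta\Lambda\cap2\BP$.
\item For each listed $\bx$, apply the $\theta$-test to $(\bx,0)$. If it rejects, set $y(\bx)=0$. Otherwise bisect $[0,4b\tau]$ to find $y(\bx)<y'\le y(\bx)+\theta\tau$ with $(\bx,y(\bx))$ accepted and $(\bx,y')$ rejected.
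\item Output $V=\theta^m\det\Lambda\cdot\sum_{\bx}y(\bx)^k$.
\end{enumerate}
\noindent\hrulefill
\end{algorithm}

The bisection in Step~4 can start because $(\bx,4b\tau)\notin(1+\theta)\BQ$.

\begin{theorem}\label{thm:fine}
For every $0<\epsilon\le1$, the approximation bound $(1+\epsilon)^n$ is attained by a deterministic algorithm that, after preprocessing in time polynomial in $n$ and $\ln(R/r)$, runs in time
\[
O(1/\epsilon)^{(n-1)/2}\cdot\left(\log_2(4/\epsilon)\right)^{O(\ln n)}.
\]
For $\epsilon\ge4^{-2^{\sqrt n}}$ this is $O(1/\epsilon)^{(n-1)/2}$.
\end{theorem}
\begin{proof}
The preprocessing is an affine map after which $R/r\le2n^2$. An $(\epsilon/20)$-estimate $V$ gives $L=(1+\epsilon/20)^{-n}V$ and $U=(1-\epsilon/20)^{-n}V$ with $U/L\le(1+\epsilon)^n$. It is thus enough to show that, for $\epsilon\le\frac1{20}$, Algorithm~\ref{alg:fine} returns an $\epsilon$-estimate within the stated time.

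We prove correctness by induction on $n$. For $n\ge3$ we have $2\le k<n$ and $\nu\le10^{-4}$. So Step~2 provides a $\theta$-test, by Lemma~\ref{thm:profile} and Theorem~\ref{thm:table}. For $a>0$, let $g_a(\bx)=\max\{t:(\bx,t)\in a\BQ\}$ on $a\BP$ and $g_a=0$ elsewhere. Then
\begin{equation}\label{eq:scale}
\int_{\R^m}g_a^k=a^n\vol\BK.
\end{equation}
Put $y(\bx)=0$ for the points of $\theta\Lambda$ that are not listed. We claim that
\begin{equation}\label{eq:height}
g_{1-2\theta}(\bx)\le y(\bx)\le g_{1+\theta}(\bx)\quad\mbox{for all }\bx\in\theta\Lambda.
\end{equation}
The upper bound holds because accepted points lie in $(1+\theta)\BQ$. For the lower bound, let $(\bx,t)\in(1-2\theta)\BQ$ with $t\ge0$. Then $\bx$ is listed, and $(\bx,t+\theta\tau)\in(1-\theta)\BQ$ because $(\bo,\tau)\in\BQ$. All points $(\bx,t')$ with $0\le t'\le t+\theta\tau$ are therefore accepted. This forces $y'>t+\theta\tau$, and so $y(\bx)>t$.

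As $\BY$ is symmetric, $\BY[\bc]\subseteq\BY$ for every $\bc$. Hence $\Lambda+\BY=\R^m$. Choose a measurable set $\BF\subseteq\theta\BY$ whose translates by $\theta\Lambda$ partition $\R^m$. Its volume is $\theta^m\det\Lambda$. For $\bw\in\BF$ we have $\pm(\bw,0)\in\theta\BQ$, so~\eqref{eq:height} gives
\[
g_{1-3\theta}(\bx+\bw)\le y(\bx)\le g_{1+2\theta}(\bx+\bw).
\]
Raise this to the power $k$, integrate over $\bw\in\BF$, and sum over $\bx\in\theta\Lambda$. By~\eqref{eq:scale}, $(1-3\theta)^n\vol\BK\le V\le(1+2\theta)^n\vol\BK$. Thus $V$ is an $\epsilon$-estimate.

It remains to bound the time. Since $k\le3n/4$, the recursion has depth $O(\ln n)$. From one level to the next, the accuracy is divided by the constant $900b$, and the ratio of the radii is multiplied by $2^{O(n)}/\nu$. Let $\lambda=n+\log_2(1/\epsilon)$ for the initial $n$ and $\epsilon$. At every level the logarithms hidden in $O^*$ are $O(\lambda^2)$, so every hidden factor is $\lambda^{O(1)}$.

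By Lemma~\ref{thm:numbers}(i) and~\eqref{eq:center}, $N(\frac2\theta\BP,\BY)\le2^{O(n)}\epsilon^{-m}$. Hence Steps~3 and~4 need $O^*(2^{O(n)}\epsilon^{-m})$ operations and executions of the $\theta$-test. By Theorem~\ref{thm:table} with $d-1=m$, all these executions together cause only $O^*(2^{O(n)}\epsilon^{-m/2})$ recursive calls. For a universal $C\ge2$, the time at each level therefore obeys
\[
T(n,\epsilon)\le C^n\lambda^C\left(\epsilon^{-m/2}\,T(k,\epsilon/(900b))+\epsilon^{-m}\right).
\]
Put $S(n,\epsilon)=\max\{1,\epsilon^{(n-1)/2}T(n,\epsilon)\}$. Because $m+(k-1)=n-1$ and $m\le(n-1)/2$, the recurrence becomes
\[
S(n,\epsilon)\le2^{O(n)}\lambda^C\,S(k,\epsilon/(900b)).
\]
In the plane $S=\lambda^{O(1)}$ by Lemma~\ref{thm:plane}. The dimensions along the recursion add up to at most $4n$, so $S(n,\epsilon)\le2^{O(n)}\lambda^{O(\ln n)}$. Finally, $\lambda\le n\log_2(4/\epsilon)$ and $n^{O(\ln n)}=2^{O(n)}$, which gives the stated time. If $\epsilon\ge4^{-2^{\sqrt n}}$, the logarithmic factor is at most $2^{O(\sqrt n\ln n)}=2^{O(n)}$.
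\end{proof}

For example, $\epsilon=1/(2n)$ gives the volume within a factor of two in time $2^{O(n)}n^{n/2}$. The algorithm of~\cite{D15} needs $2^{O(n)}n^n$ for this task.

\subsection{Optimality of the approximation bounds}\label{sec:optimal}

The two bounds of B\'ar\'any and F\"uredi~\cite{BF87,BF88} can be written as one inequality. The result is theirs in substance. We include a short proof so that the comparison is made in exactly our model.

\begin{proposition}\label{thm:lower}
Let $\epsilon>0$. Suppose that a deterministic algorithm makes at most $T$ queries and has approximation bound $(1+\epsilon)^n$ on the bodies with $n^{-1}\BB\subseteq\BK\subseteq n\BB$. Then
\[
2T+4n\ge\left(1+\frac1\epsilon\right)^{(n-1)/2}.
\]
\end{proposition}
\begin{proof}
Run the algorithm on $\BB$, with center $\bo$ and radii $n^{-1}$ and $n$. Let $\BH$ consist of the nonzero queries scaled to unit length, the standard basis vectors, and the negatives of the latter. Then $|\BH|\le M:=T+2n$. The bodies $\BK_1=\conv\BH$ and $\BK_2=\BK_1^\circ$ are valid inputs and give the same answers as $\BB$. Hence $\vol\BK_2/\vol\BK_1\le(1+\epsilon)^n$.

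Let $\xi=\max_{\bv\in\BH}\bu^\T\bv$, where $\bu$ is uniform on the unit sphere. Urysohn's inequality~\cite{S14} gives $\vol\BK_1\le(\mathsf E\xi)^n\vol\BB$. Polar coordinates and Jensen's inequality give $\vol\BK_2=\mathsf E(\xi^{-n})\vol\BB\ge(\mathsf E\xi)^{-n}\vol\BB$. Thus $\mathsf E(\xi^2)\ge(\mathsf E\xi)^2\ge1/(1+\epsilon)$.

A cap of base radius $\sqrt t$ that lies in a hemisphere has no more area than a hemisphere of radius $\sqrt t$. So the probability that $1-\xi^2\le t$ is at most $\frac M2t^{(n-1)/2}$. With $t_0=(2/M)^{2/(n-1)}$,
\[
\frac{\epsilon}{1+\epsilon}\ge\mathsf E(1-\xi^2)\ge\int_0^{t_0}\left(1-(t/t_0)^{(n-1)/2}\right)dt=\frac{n-1}{n+1}\,t_0\ge(2M)^{-2/(n-1)},
\]
where the last step uses $\frac{n+1}{n-1}\le e^{2/(n-1)}$.
\end{proof}

Let $\epsilon^*(n,T)$ be the infimum of the $\epsilon>0$ for which a deterministic algorithm attains the approximation bound $(1+\epsilon)^n$ in time $T$ on the bodies of Proposition~\ref{thm:lower}. The two algorithms together determine this quantity up to a constant factor.

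\begin{corollary}\label{thm:all}
There is a universal constant $c_0\ge2$ such that, whenever $n^{c_0}\le T\le2^{2^{\sqrt n}}$,
\[
\epsilon^*(n,T)=\Theta\left(\frac{1}{T^{2/(n-1)}-1}\right).
\]
\end{corollary}
\begin{proof}
Put $a=2/(n-1)\le2$. As $T\ge2n\ge4$, we have
\[
(2T+4n)^a-1\le4^a(T^a-1)+(4^a-1)\le17(T^a-1).
\]
The lower bound now follows from Proposition~\ref{thm:lower}.

For the upper bound, choose $C$ such that the algorithm of Theorem~\ref{thm:fine}, preprocessing included, takes time at most $(C/\epsilon)^{(n-1)/2}$ on these bodies for $4^{-2^{\sqrt n}}\le\epsilon\le1$. If $T^a\ge C$, then $\epsilon=CT^{-a}$ lies in this range and is attained in time $T$. If $T^a<C$, then $\ln T=O(n)$ and $T^a-1=O(\ln T/n)$. In that case apply Theorem~\ref{thm:coarse} with $k=\Theta(\ln T)$, taken small enough that $k\le n$ and the factor $2^{O(k)}$ is at most $\sqrt T$. For large $c_0$ the polynomial factor is also at most $\sqrt T$. This gives $\epsilon^*(n,T)\le2\kappa n/k=O(n/\ln T)$.
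\end{proof}

\section{Concluding remarks}\label{sec:remark}

Both lower bounds of B\'ar\'any and F\"uredi are attained by deterministic algorithms, in running time as well as in the number of queries. Up to a constant factor in $\epsilon$, no convex body is harder to measure than the ball. In both algorithms the saving comes from covering blocks of coordinates rather than the whole space.

Several finer questions are not settled here. Our constants are large, and the algorithms are not meant for practical use. We do not know whether the constant in Proposition~\ref{thm:lower} is asymptotically exact. Algorithm~\ref{alg:fine} stores a table of exponential size, whereas the slower algorithm of~\cite{D15} works in polynomial space, and it would be interesting to have both properties at once. Finally, the lower bounds rely on the oracle. They do not rule out much faster deterministic algorithms for a polytope given by its inequalities.

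\end{document}
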